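\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Bethe--Sommerfeld Conjecture for Quasi-Periodic Potentials]{Discrete Bethe--Sommerfeld Conjecture for \\ Quasi-Periodic Potentials}
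\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete Schr\"odinger operators in dimension $d\ge2$ whose potential is small, analytic, and quasi-periodic with any number of frequencies. On $\Z^d$ with $d\geq3$, we prove that for almost every frequency the spectrum is a single interval at all sufficiently small couplings. On $\Z^2$, on the triangular lattice, and on the square lattice with next-nearest neighbor interactions, we prove the same for a set of couplings that has density one at zero. In the same sense, the spectrum on the hexagonal lattice has at most one gap, located near the Dirac energy. The potential need not be separable or generic. These results follow from a theorem on general periodic graphs, which also gives interval spectrum at most large couplings for every analytic Morse potential on a torus of dimension at least two.
\end{abstract}
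\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Bethe--Sommerfeld conjecture asserts that a periodic Schr\"odinger operator in dimension $d\ge2$ has no spectral gaps at high energy. It is a theorem for smooth potentials; see Parnovski \cite{P}, Veliev \cite{V}, and the references there. On a lattice, weak coupling takes the place of high energy, and one asks whether a small potential can break the spectrum of the Laplacian into pieces. For periodic potentials this was answered on $\Z^2$ by Kr\"uger \cite{K11} and Embree--Fillman \cite{EF}, and on $\Z^d$ by Han--Jitomirskaya \cite{HJ} and Filonov--Kachkovskiy \cite{FK}. Fillman and Han \cite{FH} treated the triangular lattice, the hexagonal lattice, and the square lattice with next-nearest neighbor interactions, which they call the \emph{EHM lattice}. In each case gaps can open only at a few exceptional energies. The admissible size of the potential depends on the period, so these theorems do not pass to quasi-periodic potentials by approximation.

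For quasi-periodic potentials the resonances are dense in momentum space, and in one dimension they typically produce Cantor spectrum. Cantor spectrum also occurs for some multidimensional limit-periodic \cite{DFG} and quasi-periodic \cite{HLQZ} operators. In the positive direction, Karpeshina, Parnovski and Shterenberg \cite{KPS} showed that in the continuum the spectrum contains a half-line, for trigonometric polynomials with almost any frequencies. On $\Z^d$, Takase \cite{T} obtained interval spectrum for small \emph{separable} potentials, where the spectrum is a sum of one-dimensional spectra. He asked whether the Bethe--Sommerfeld theorems extend to discrete quasi-periodic operators that are not separable, for almost all frequencies.

The closest earlier work is that of Goldstein, Schlag and Voda \cite{GSV} on a conjecture of Chulaevsky and Sinai \cite{CS}. They proved that a multi-frequency operator on $\Z$ has interval spectrum at large coupling, for every Diophantine frequency. Their sampling function must be an analytic Morse function that attains each global extremum only once and satisfies two further non-degeneracy conditions. By Aubry duality, this covers a single cosine potential on $\Z^d$ for suitable hopping terms. The hypotheses fail for the dispersion relations of $\Z^2$ and of the triangular and EHM lattices, and the case of $\Z^2$ is left undecided in that paper.

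We answer Takase's question for all analytic potentials when $d\ge3$, and up to a set of couplings of density zero when $d=2$. Two parts of the strategy come from earlier work. We control Green's functions by the scheme of Bourgain--Goldstein--Schlag \cite{BGS}, Bourgain \cite{B07} and Jitomirskaya--Liu--Shi \cite{JLS}, which combines semi-algebraic sets with Cartan's estimate. To place an energy in the spectrum, we follow a shrinking piece of its Fermi surface through a sequence of scales, as in \cite{GSV,KPS}; see also \cite{K12}. Three difficulties call for new arguments.
\begin{itemize}
\item A piece of the Fermi surface is lost if a translate of it by a frequency of the potential lies in another sheet. This is known as \emph{nesting}. We show that the nesting vectors of all energies together form a thin set, with no knowledge of the shape of the other sheets. The proof rests on Lebesgue's covering theorem, and needs only that there be fewer than $d$ free parameters.
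\item At the exceptional energies of the square, triangular and EHM lattices, the free Fermi curve consists of straight lines and is perfectly nested. We show that the energies at which a perturbed sheet is nearly flat fill a few very short intervals, which contribute few nesting vectors.
\item At spectral edges and Dirac points the Fermi surface shrinks to finitely many points, which may resonate with each other. This has no counterpart at high energy. We start from an arbitrary boundary point of the spectrum and show that an interval of fixed length on one side of it lies in the spectrum.
\end{itemize}

\subsection{Main Results}
Let $d\geq2$, $b\ge1$, and $\T=\R/\Z$. Consider a $\Z^d$-periodic graph with $\nu$ vertices in a fundamental domain, and identify its Hilbert space with $\ell^2(\Z^d,\C^\nu)$. As in \cite{FH}, its Laplacian $H_0$ is the adjacency operator. Fix a real-analytic function $V$ from $\T^b$ to the Hermitian $\nu\times\nu$ matrices; ordinary potentials correspond to diagonal $V$. We study
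\begin{equation}\label{eq:H}
[H\psi](x)=[H_0\psi](x)+\lambda V(\theta+\omega^\top x)\psi(x),\qquad x\in\Z^d,
\end{equation}
where $\theta\in\T^b$, $\lambda\in\R$, and the frequency matrix $\omega$ belongs to $\Omega=[0,1]^{d\times b}$. For almost every $\omega$ the spectrum does not depend on $\theta$, and we denote it by $\Sigma=\Sigma_{\omega,\lambda}$.

We say that a property of $\Sigma$ holds \emph{for all small couplings} if, for almost every $\omega$, it holds for all $\lambda$ in a neighborhood of $0$. We say that it holds \emph{for most small couplings} if both of the following are true:
\begin{itemize}
\item for almost every $\omega$, the set of $\lambda$ for which it fails has Lebesgue density zero at $\lambda=0$;
\item the measure of the set of $\omega$ for which it fails tends to zero as $\lambda\to0$.
\end{itemize}

\subsection{The Square Lattice}

\begin{theorem}[Bethe--Sommerfeld for the square lattice]\label{t:sq}
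Let $H_0$ be the Laplacian on $\Z^d$, and let $V:\T^b\to\R$ be any real-analytic function.
\begin{enumerate}
\item If $d\geq3$, then for almost every $\omega$ there is $\lambda_*>0$ such that $\Sigma_{\omega,\lambda}$ is a single interval whenever $|\lambda|\le\lambda_*$.
\item If $d=2$, then $\Sigma$ is a single interval for most small couplings.
\end{enumerate}
\end{theorem}

Some frequencies have to be excluded, since the periodic potentials that open gaps in \cite{EF,FH,HJ} have the form \eqref{eq:H} with rational $\omega$. We do not know whether any couplings have to be excluded when $d=2$.

\subsection{The Triangular, EHM, and Hexagonal Lattices}
Small periodic potentials can open a gap at $-2$ on the triangular lattice, at $-1$ on the EHM lattice, and at $0$ and $\pm1$ on the hexagonal lattice \cite{FH}. Of these, only the gap at the Dirac energy $0$ survives for typical frequencies and couplings.

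\begin{theorem}[Bethe--Sommerfeld for the triangular and EHM lattices]\label{t:tri}
On the triangular and EHM lattices, for every real-analytic $V$, the set $\Sigma$ is a single interval for most small couplings.
\end{theorem}

\begin{theorem}[Bethe--Sommerfeld for the hexagonal lattice]\label{t:hex}
On the hexagonal lattice, for every real-analytic $V$ and every $\delta>0$, the following holds for most small couplings: $\Sigma$ has at most one gap, and any gap lies in $(-\delta,\delta)$.
\end{theorem}

Theorem~\ref{t:hex} is sharp, because $V=\mathrm{diag}(1,-1)$ opens the gap $(-|\lambda|,|\lambda|)$.

\subsection{General Periodic Graphs}
Define the Floquet matrix $h(k)$, $k\in\T^d$, by $H_0(e^{2\pi ik\cdot x}\xi)=e^{2\pi ik\cdot x}h(k)\xi$ for $\xi\in\C^\nu$. From now on $h$ may be any real-analytic Hermitian matrix function, so weights and exponentially decaying hopping are allowed. Put
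\[
P(k,E)=\det(h(k)-E).
\]
We always assume that there are no flat bands, that is, $P(\cdot,E)\not\equiv0$ for every $E$. At a zero $(\kappa,E_0)$ of $P$ with $\nabla_kP\neq0$, the eigenvalue $E_0$ of $h(\kappa)$ is simple and continues to an analytic eigenvalue $e(k)$ near $\kappa$.

\begin{definition}
An energy $E_0\in\sigma(H_0)$ is called
\begin{itemize}
\item \emph{regular} if there is such a zero $(\kappa,E_0)$ for which $\partial_ve\not\equiv0$ for every $v\in\R^d\setminus\{0\}$;
\item \emph{strongly regular} if there is such a zero for which no $v\neq0$ is tangent to the surface $\{e=E_0\}$ at all of its points near $\kappa$;
\item \emph{elliptic} if every zero of $P(\cdot,E_0)$ is a critical point with definite Hessian.
\end{itemize}
\end{definition}

Strongly regular energies are regular, but the Fermi surface of a regular energy may be flat. The models for elliptic energies are non-degenerate band edges and conical points.

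\begin{theorem}\label{t:general}
Suppose that every point of $\sigma(H_0)$ is regular or elliptic. Let $\sigma(H_0)$ have $p$ components and $p'$ elliptic energies in its interior. Then $\Sigma$ consists of at most $p+p'$ intervals for most small couplings. If $d\ge3$ and every point of $\sigma(H_0)$ is strongly regular or elliptic, this holds for all small couplings.
\end{theorem}

\begin{corollary}\label{c:large}
Let $h:\T^d\to\R$ be a real-analytic Morse function, $d\geq2$, and let $\Delta$ be the Laplacian on $\Z^b$. Then the spectrum of $\Delta+\lambda^{-1}h(k+\omega n)$ on $\ell^2(\Z^b)$ is a single interval for most small $\lambda$.
\end{corollary}

Thus the Morse condition is the only hypothesis of \cite{GSV} that is needed, and the lattice may have any dimension. The price is that we exclude parameters by measure, whereas \cite{GSV} covers all Diophantine frequencies and all large couplings.

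\medskip
Section~\ref{sec:floquet} reduces these results to a local statement, Theorem~\ref{t:local}. Section~\ref{sec:sa} collects facts on semi-algebraic sets, and Section~\ref{sec:res} estimates the resonant sets. We construct the perturbed Fermi surface in Section~\ref{sec:fermi}, rule out nesting in Section~\ref{sec:nest}, and prove Theorem~\ref{t:local} in Section~\ref{sec:gaps}.

\section{Floquet Theory and Duality}\label{sec:floquet}

For $k\in\T^d$, define the dual operator on $\ell^2(\Z^b,\C^\nu)$ by
\[
[\widehat H(k)u]_n=h(k+\omega n)u_n+\lambda\sum_{m\in\Z^b}\widehat V_{n-m}u_m,
\]
where the Fourier coefficients of $V$ satisfy $|\widehat V_n|\le Ce^{-c|n|}$. The Fourier transform in $(x,\theta)$, followed by a shift in $k$, identifies $\int^\oplus H\,d\theta$ with $\int^\oplus\widehat H(k)\,dk$. We discard once and for all the null set of $\omega$ for which $\omega\Z^b$ is not dense in $\T^d$ or $\omega^\top\Z^d$ is not dense in $\T^b$. Both families are covariant and norm continuous, so their spectra are constant and
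\begin{equation}\label{eq:dual}
\sigma(\widehat H(k))=\Sigma\qquad\text{for every }k\in\T^d.
\end{equation}
The following theorem contains the substance of the paper.

\begin{theorem}\label{t:local}
Let $E_0\in\sigma(H_0)$, let $a>0$ be sufficiently small, and put $I=[E_0-a,E_0+a]$. The following hold for most small couplings.
\begin{enumerate}
\item If $E_0$ is regular, then $I\subset\Sigma$.
\item If $E_0$ is elliptic, then every $E\in I\cap\partial\Sigma$ satisfies $[E,E+3a]\subset\Sigma$ or $[E-3a,E]\subset\Sigma$.
\end{enumerate}
If $d\geq3$ and $E_0$ is strongly regular or elliptic, they hold for all small couplings.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Cover $\sigma(H_0)$ by the interiors of finitely many intervals $I$. For small $\lambda$ they cover $\Sigma$, which lies within $C|\lambda|$ of $\sigma(H_0)$. If $E_0$ is regular, the interior of $I$ contains no point of $\partial\Sigma$. If $E_0$ is elliptic, $I$ contains at most two such points, since the middle one of three would violate (2). If in addition $E_0\in\partial\sigma(H_0)$, one of the alternatives in (2) is impossible for small $a$ and $\lambda$, and $I$ contains at most one point of $\partial\Sigma$. Hence $\Sigma$ has at most $2p+2p'$ boundary points, and by (2) it has no isolated points.
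\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:large}]
The maximum and minimum of $h$ are elliptic. Every intermediate level set separates $\T^d$, so it is infinite and contains a non-critical point. Since $h$ has a non-degenerate critical point, $\partial_vh\not\equiv0$ for $v\ne0$. Thus the intermediate energies are regular. Apply Theorem~\ref{t:general} and \eqref{eq:dual} with $V(\theta)=\sum_l2\cos2\pi\theta_l$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:sq}, \ref{t:tri}, and \ref{t:hex}]
Write $c_l=\cos2\pi k_l$. The Floquet matrices of the square, triangular, and EHM lattices are the scalars
\[
h_{\rm sq}=2\sum_lc_l,\qquad h_{\rm tri}=|1+e^{2\pi ik_1}+e^{2\pi ik_2}|^2-3,\qquad h_{\rm EHM}=(1+2c_1)(1+2c_2)-1.
\]
Each has its maximum at $0$. The minima are at $(\frac12,\dots,\frac12)$, at $\pm(\frac13,-\frac13)$, and at $(0,\frac12)$ and $(\frac12,0)$, respectively. All these points are non-degenerate. Along the open segments from $0$ to $(\frac12,\dots,\frac12)$, $(\frac13,-\frac13)$, and $(0,\frac12)$, the respective functions have negative derivative. So all intermediate energies are regular, which gives Theorem~\ref{t:sq}(2) and Theorem~\ref{t:tri}.

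For Theorem~\ref{t:sq}(1) we check strong regularity. A vector that is tangent to a level surface at all nearby points lies in the kernel of the Hessian restricted to the tangent space. It therefore suffices to find a non-critical point where this restriction is non-degenerate. If $0<|E_0|<2d$, take all $c_l=E_0/2d$; the Hessian is then a nonzero multiple of the identity. If $E_0=0$, take $c_l=1/d$ for $l<d$ and $c_d=-(d-1)/d$. The restriction is non-degenerate exactly when $\sum_l(1-c_l^2)/c_l\neq0$. This sum equals $d(d-1)-d/(d-1)$, which is positive for $d\ge3$.

On the hexagonal lattice, $P=E^2-3-h_{\rm tri}$. Hence $0$ and $\pm3$ are elliptic, and the other points of $[-3,3]$ are regular. The proof of Theorem~\ref{t:general}, with $a<\delta$, shows that apart from $\min\Sigma$ and $\max\Sigma$ there are at most two boundary points, both in $(-\delta,\delta)$.
\end{proof}

\subsection*{Notation}
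Constants $C,c>0$ depend only on $h$, $V$, and $E_0$. We choose a large perfect square $A$ and then an integer $N_0$ that is large in terms of everything else. All estimates are understood for such $N_0$. For $j\geq0$ put
\begin{equation}\label{eq:scales}
N_j=N_0^{A^j},\qquad L_j=N_{j+3},\qquad r_j=e^{-N_j},\qquad \eps_j=\exp(-L_j^{2/3}),\qquad\lambda_0=e^{-N_4}.
\end{equation}
We assume that $|\lambda|\le\lambda_0$ and that $E$ lies in a fixed compact interval containing a neighborhood of $\sigma(H_0)$. We write
\[
z=(k,E),\qquad z+\omega n=(k+\omega n,E),\qquad T(z)=\widehat H(k)-E.
\]
Points and balls are real unless we say otherwise, and $B(z,r)$ is a closed ball. On $\Z^b$ we use the maximum norm. We write $\delta_0$ for the matrix-valued sequence equal to the identity at $0$ and to zero elsewhere, and we measure such sequences in the Hilbert--Schmidt norm.

\section{Semi-Algebraic Sets}\label{sec:sa}

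A semi-algebraic set has \emph{degree} at most $B\geq2$ if it is defined by a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. Subsets of $\T^d$ are identified with their lifts to $[0,1]^d$. The number of real variables will always be bounded in terms of $d$ and $b$. We use the following standard facts; see \cite{BPR} and \cite[Chapter 9]{B05}.

\begin{itemize}
\item[(S1)] A set defined from sets of degree $B$ by a first-order formula of bounded length has degree at most $B^C$. The projection of a bounded set of degree $B$ onto some of the coordinates has a right inverse whose graph has degree at most $B^C$. A semi-algebraic map on a subset of $\R^d$ is continuous off a null set.
\item[(S2)] A subset of $[0,1]^d$ of degree $B$ and measure $\mu>0$ contains a cube of side $\mu B^{-C}$.
\item[(S3)] (\cite[Lemma 9.9]{B05}; see also \cite[\S2.3]{JLS}.) Let $X\subset[0,1]^d\times[0,1]^d$ have degree $B$ and measure less than $\eta$, where $\log B\ll\log(1/\eta)$, and let $\eps>\eta^{1/2d}$. Then $X=X'\cup X''$, where the projection of $X'$ to the first factor has measure at most $B^C\eps$, and $X''$ meets every steep $d$-plane in $d$-dimensional measure at most $B^C\eps^{-1}\eta^{1/2d}$. Here a plane is steep if the projections onto it of the coordinate vectors of the first factor are shorter than $\eps/100$.
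\end{itemize}

We need three consequences. The last two are versions of Bourgain's elimination lemmas \cite{B05,B07}, adapted to a full frequency matrix. Sections of a set are denoted by $X(\omega)$, $X(p)$, and so on.

\begin{lemma}\label{l:fiber}
Let $q<d$, and let $X\subset[0,1]^d\times\R^q$ be bounded and of degree $B$. Suppose that its projection to $[0,1]^d$ has measure at least $\mu$, and let $0<t\le\mu B^{-C}$. Then some section $X(p)$, $p\in\R^q$, contains a connected set that lies in a cube of side $t$ and meets two opposite faces of it.
\end{lemma}

\begin{lemma}\label{l:one}
Let $X\subset\Omega\times\T^d$ have degree $B$, let $2\le L\le L'$, and let $\eta\le(BL')^{-C}$ with $C$ large. The set of $\omega$ such that $\mes X(\omega)\le\eta$ and $\omega n\in X(\omega)$ for some $L<|n|\le L'$ has measure at most $B^C/L$.
\end{lemma}

\begin{lemma}\label{l:many}
Let $K=2^{d+2}$, let $D\geq D_0(d,b)$ be an integer, let $R$ be large, and put $R_i=R^{D^i}$. Let $\CB$ be a compact set of points $(\omega,\lambda,k,E)$ of degree at most $R$. Outside a set of $\omega$ of measure $R^{-2}$, the following holds. If $\mes\CB(\omega,\lambda,E)\le e^{-(\log R)^2}$ for all $(\lambda,E)$, then for every $(\lambda,k,E)$ there is $1\le i\le K$ such that
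\[
k+\omega n\notin\CB(\omega,\lambda,E)\qquad\text{for all }R_{2i-1}<|n|\le R_{2i}.
\]
\end{lemma}

\subsection{Proofs of Lemmas \ref{l:fiber}, \ref{l:one}, and \ref{l:many}}

\begin{proof}[Proof of Lemma~\ref{l:fiber}]
By (S1) and (S2), there are a closed cube of side $t$ and a continuous semi-algebraic map $p$ on it with $(x,p(x))\in X$. Cover the range of $p$ by finitely many closed boxes of diameter at most $\eps$, with multiplicity at most $q+1\le d$. The components of their preimages form a finite closed cover of the cube with multiplicity at most $d$. By Lebesgue's covering theorem, one of them meets two opposite faces. Let $\eps\to0$ and take a Hausdorff limit along a subsequence. The limit is connected, and $p$ is constant on it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:one}]
Delete from $X$ every section that contains a cube of side $2\eta^{1/d}$. This keeps the sections of measure at most $\eta$. By (S1) and (S2), the remaining set has degree $B^C$ and all its sections have measure less than $\eta'=B^C\eta^{1/d}$.

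Fix $1\leq l\le b$, consider those $n$ with $|n|=|n_l|$, and freeze all columns of $\omega$ except the $l$th. Apply (S3) with $\eps=100/L$. The graph of $\omega n$ modulo $\Z^d$, as a function of that column, lies in at most $(3L')^d$ steep planes. So the columns in question have measure at most $B^C/L+(3L')^{b+d}B^CL(\eta')^{1/2d}\le B^C/L$. Integrate over the other columns and sum over $l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:many}]
First let $Z\subset\R\times[0,1]^m$ be compact and of degree $B$, with $\mes Z(t)\le\eta$ for all $t\in\R$. For each $x$, the set $\{t:x\in Z(t)\}$ is a union of at most $B^C$ closed intervals. If two closed intervals meet, one contains an endpoint of the other. By Fubini's theorem,
\[
\mes\bigcup_tZ(t)\times Z(t)\le B^C\eta .
\]
Apply this successively to the $d+2$ parameters $(\lambda,k,E)$, with $\eta=e^{-(\log R)^2}$. For $\omega$ satisfying the hypothesis, the set
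\[
X^{(K)}(\omega)=\bigcup_{\lambda,k,E}\big(\CB(\omega,\lambda,E)-k\big)^K\subset(\T^d)^K
\]
then has measure at most $R^C\eta$.

Let $\delta=\eta^{1/(2dK)}$. Define $X^{(i-1)}(\omega)$ as the set of $(x_1,\dots,x_{i-1})$ over which the section of $X^{(i)}(\omega)$ contains a cube of side $\delta$. These sets have degree $R^C$, jointly with $\omega$. Since $\mes X^{(i-1)}(\omega)\le\delta^{-d}\mes X^{(i)}(\omega)$, the set $X^{(1)}(\omega)$ contains no cube of side $\delta$.

If the conclusion fails, then $(\omega n_1,\dots,\omega n_K)\in X^{(K)}(\omega)$ for some $n_i$ with $R_{2i-1}<|n_i|\le R_{2i}$. Take the least $i\geq1$ with $(\omega n_1,\dots,\omega n_i)\in X^{(i)}(\omega)$. The section of $X^{(i)}(\omega)$ over $(\omega n_1,\dots,\omega n_{i-1})$ contains $\omega n_i$, and by (S2) it has measure at most $R^C\delta$. For fixed $n_1,\dots,n_{i-1}$, these sections form a subset of $\Omega\times\T^d$ of degree $R_{2i-2}^C$. Apply Lemma~\ref{l:one} and sum over $i$ and $n_1,\dots,n_{i-1}$. The total measure is at most $\sum_iR_{2i-2}^{C}/R_{2i-1}$ with $C$ independent of $D$, and this is less than $R^{-2}$ for large $D$.
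\end{proof}

\section{Resonant Sets}\label{sec:res}

We measure resonance at the origin by how well $Tu=\delta_0$ can be solved locally. Let
\[
\Phi_N(z)^2=\min_u\Big(\|T(z)u-\delta_0\|^2+e^{-2\sqrt N}\|u\|^2\Big),
\]
where $u$ ranges over matrix-valued sequences supported in $\{|n|\le N\}$. This is non-increasing in $N$. Testing with the minimizer, and with $u=\delta_0(h(k)-E)^{-1}$, gives
\begin{equation}\label{eq:Phi}
\Phi_N(z')\le C\Phi_N(z)\ \text{ if }|z'-z|\le e^{-\sqrt N},\qquad |P(z)|\,\Phi_N(z)\le C\big(|\lambda|+e^{-\sqrt N}\big).
\end{equation}

For $M\ge N_0$ we approximate $\Phi_M$ as follows. Restrict the output of $T$ to $|n|\le 2M$, and replace each $h(k+\omega n)$ by a polynomial in $(k,\omega)\in[0,1]^d\times\Omega$ of degree $M^C$, with error $e^{-M}$. If $M\le N_4$, also replace $\lambda$ by $0$, so that only the site $0$ matters. Minimizers have norm at most $Ce^{\sqrt M}$, so the resulting function $\widetilde\Phi_M$ satisfies $|\widetilde\Phi_M-\Phi_M|\le e^{-\sqrt M}$. Its square is a sum of $\nu$ quotients of Gram determinants with positive denominators. Define the \emph{resonant set}
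\[
\CB_N=\{z:\widetilde\Phi_M(z)\geq M^{-b-1}\text{ for all }N_0\le M\le N\},
\]
with $k$ projected to $\T^d$, and let $\CB_N(E)\subset\T^d$ be its section. These sets decrease with $N$. Jointly with $(\omega,\lambda)$ they are compact and of degree $N^C$, and for $N\le N_4$ they do not depend on $(\omega,\lambda)$. We also need the increasing family of open \emph{non-resonant sets}
\[
\CR_N=\bigcup_{N_0\le M\le N}\{z:\dist(z,\CB_M^c)<e^{-\sqrt M}\},
\]
which likewise have degree $N^C$. The main result of this section is a large deviation estimate of the kind proved in \cite{B07,JLS}, with a set of frequencies that is independent of $\lambda$.

\begin{theorem}\label{t:ldt}
There are $\tau>0$, independent of $A$ and $N_0$, and a set $\Omega_0\subset\Omega$ with $\mes(\Omega\setminus\Omega_0)\le C/N_0$, such that for all $\omega\in\Omega_0$, $|\lambda|\le\lambda_0$, $N\ge N_0$, and $E$,
\begin{equation}\label{eq:ldt}
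\mes\{k:\dist((k,E),\CB_N)\le e^{-\sqrt N}\}\le e^{-N^\tau}.
\end{equation}
\end{theorem}

We take $\sqrt A\geq4/\tau$. The proof uses two lemmas. The first is proved at the end of the section. The second is Cartan's estimate \cite[Lemma 2.15]{GS}.

\begin{lemma}\label{l:absorb}
Let $N\geq N_0$, let $z$ be real, and let $z'$ be complex with $|z'-z|\le e^{-3\sqrt N}$.
\begin{enumerate}
\item Let $Q$ be the indicator of a subset of $\Z^b$ outside of which $z+\omega n\in\CR_N$. Then $\|(T(z')+iQ)^{-1}\|\le e^{3\sqrt N}$.
\item Let $L\geq N^4$, and suppose that $z+\omega n\in\CR_N$ for $L/10<|n|\le L$. If $w\in\ell^2$ and $(T(z')w)_n=0$ for $0<|n|\le L$, then the restriction $\psi$ of $w$ to $|n|\le L/2$ satisfies
\[
\|T(z')\psi-\delta_0\,(T(z')w)_0\|\le e^{-2L^{2/3}}\|w\|.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:cartan}
There is $c_d>0$ with the following property. Let $S\geq1$, and let $g$ be holomorphic with $|g|\le e^S$ on the complex ball of radius $\rho$ about $k_0\in\R^d$. If $|g|\geq e^{-S}$ at some point of $B(k_0,c_d\rho)$, then for all $t>0$,
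\[
\mes\{k\in B(k_0,c_d\rho):|g(k)|\le e^{-t}\}\le C\rho^d\exp\big(-c(t/S)^{1/d}\big).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{t:ldt}}
Take $D$ large in Lemma~\ref{l:many} and put $\tau=D^{-2K}$. For each integer $R$ with $M=\lfloor R^\tau\rfloor\geq N_0$, the set $\CB_M$ has degree at most $R$. Remove the corresponding exceptional sets of Lemma~\ref{l:many} from $\Omega$, and call the remainder $\Omega_0$.

By \eqref{eq:Phi}, the set in \eqref{eq:ldt} lies in $\{k:\Phi_N(k,E)\geq N^{-b-2}\}$. If $N\le N_1$, it therefore lies in $\{k:|P(k,E)|\le e^{-\sqrt N/2}\}$. There are no flat bands, so Lemma~\ref{l:cartan} and compactness bound its measure by $C\exp(-cN^{1/2d})$, uniformly in $E$. This gives \eqref{eq:ldt}.

Now let $N>N_1$ and assume \eqref{eq:ldt} at all smaller scales. Put $R=\lfloor N^\tau\rfloor$, $M=\lfloor R^\tau\rfloor\geq N_0$, and $\rho=e^{-3\sqrt M}$. Fix $k_0$ and $E$. Lemma~\ref{l:many} gives $L\in[R^{D^2},N]$ such that $k_0+\omega n\notin\CB_M(E)$ for $L^{1/D}<|n|\le L$. Let $Q$ and $Q'$ be the indicators of $\{|n|\le L^{1/D}\}$ and $\{|n|>L\}$. Put
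\[
G=(T+iQ+iQ')^{-1},\qquad G'=(T+iQ')^{-1},\qquad F=1-iQGQ\ \text{ on }\operatorname{ran}Q.
\]
By Lemma~\ref{l:absorb}(1), $G$ is holomorphic with $\|G\|\le e^{3\sqrt M}$ on the complex ball $|k-k_0|\le\rho$. There $G'$ exists if and only if $F$ is invertible, and then
\[
F^{-1}=1+iQG'Q,\qquad G'=G+iGQF^{-1}QG.
\]
Since $D$ is large, $4\sqrt R\operatorname{rank}Q\le L^{1/8}$. In particular $|\det F|\le\exp(L^{1/8})$.

By \eqref{eq:ldt} at scale $R$, the set of $k$ with $k+\omega n\in\CB_R(E)$ for some $|n|\le L$ has measure at most $(3N)^be^{-M}\ll\rho^d$. Choose $k_1\in B(k_0,c_d\rho)$ outside it. Lemma~\ref{l:absorb}(1) gives $\|G'(k_1)\|\le e^{3\sqrt R}$, so $|\det F(k_1)|\ge\exp(-L^{1/8})$. By Lemma~\ref{l:cartan}, $|\det F|\geq\exp(-L^{1/3})$ on $B(k_0,c_d\rho)$ outside a set of measure $\rho^de^{-R^2}$. At the remaining points, $\|G'\|\le\exp(2L^{1/3})$. Apply Lemma~\ref{l:absorb}(2) to $w=G'\delta_0$ and use $\psi$ as a test function:
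\[
\Phi_N(k,E)\le C\big(e^{-2L^{2/3}}+e^{-\sqrt N}\big)e^{2L^{1/3}}<N^{-b-2}.
\]
Covering $\T^d$ by $C\rho^{-d}$ such balls bounds the measure in \eqref{eq:ldt} by $Ce^{-R^2}\le e^{-N^\tau}$. \qed

\subsection{Proof of Lemma \ref{l:absorb}}
Suppose that $z\in\CR_N$. By \eqref{eq:Phi}, $\Phi_M(z)\le M^{-b}$ for some $N_0\le M\le N$. Let $u$ be the minimizer and $\varphi=T(z)u-\delta_0$. The Cauchy--Schwarz inequality for $|m|\le2M$, and the decay of $\widehat V$ for $|m|>2M$, give
\[
\sum_m|u_m|\le e^{\sqrt M},\qquad\sum_me^{|m|/M}|\varphi_m|\le\tfrac14.
\]
Since $T(z)$ is self-adjoint, $w_0=\sum_mu_m^*(T(z)w)_m-\sum_m\varphi_m^*w_m$. Also, $T(z')-T(z)$ is block diagonal with norm at most $Ce^{-3\sqrt N}$. By covariance, whenever $z+\omega n\in\CR_N$ we obtain
\begin{equation}\label{eq:site}
|w_n|\le a_n+\tfrac12\sup_me^{-|m-n|/N}|w_m|,\qquad a_n=e^{\sqrt N}\max_{|m-n|\le N}|(T(z')w)_m|.
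\end{equation}
At any site the same inequality holds trivially with $a_n=|w_n|$. Choose one of the two options at each site, multiply by $e^{-|n-n_0|/N}$, and take the supremum over $n$. This yields
\begin{equation}\label{eq:max}
|w_{n_0}|\le2\sup_ne^{-|n-n_0|/N}a_n.
\end{equation}

For (1), first let $z'=z$. By \eqref{eq:max}, $\|w\|\le\Theta(\|Tw\|+\|Qw\|)$ with $\Theta=CN^be^{\sqrt N}$. Taking the imaginary part of the quadratic form gives $\|Qw\|^2\le\|(T\pm iQ)w\|\,\|w\|$. Together these imply $\|w\|\le6\Theta^2\|(T\pm iQ)w\|$. So $T(z)+iQ$ has an inverse of norm at most $6\Theta^2$, and a Neumann series handles $z'$.

For (2), we may take $a_n=0$ for $L/10<|n|\le L-N$ and $a_n=|w_n|$ elsewhere. Then $|w_n|\le2e^{-L/(10N)}\|w\|$ for $L/4\le|n|\le3L/4$. The vector to be estimated is $[T(z'),\chi]w$, where $\chi$ is the indicator of $\{|n|\le L/2\}$. A nonzero entry $(n,m)$ of this commutator has either $L/4\le|m|\le3L/4$ or $|n-m|\geq L/4$. Hence its norm is at most $L^C(e^{-L^{3/4}/10}+e^{-cL})\|w\|$. \qed

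\section{The Perturbed Fermi Surface}\label{sec:fermi}

Divide $\Z^b\setminus\{0\}$ into the shells
\[
\CS_1=\{0<|n|\le L_1\},\qquad\CS_j=\{L_{j-1}<|n|\le L_j\}\quad(j\geq2).
\]
Let $\CG_0$ be the set of all $z$, and let
\[
\CG_j=\{z\in\CG_{j-1}:z+\omega n\in\CR_{N_j}\text{ for all }n\in\CS_j\}.
\]
This set is open, and it has degree $L_j^C$ jointly with $(\omega,\lambda)$. On $\CG_j$ we replace $P$ by a function whose zeros describe the Fermi surface at scale $L_j$.

\begin{theorem}\label{t:f}
Fix an integer $m_0\geq2$. There are functions $f_j$, holomorphic on the complex $r_j$-neighborhood of $\CG_j$ and real at real points, such that $f_0=P$ and the following hold.
\begin{enumerate}
\item On the domain of $f_{j+1}$, the function $f_{j+1}-f_j$ and its derivatives up to order $m_0$ are bounded by $\eps_j^{1/3}$.
\item If $z=(k,E)\in\CG_j$, then $\dist(E,\Sigma)\le C(|f_j(z)|^{1/\nu}+\eps_j)$.
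\item If $z\in\CG_j$, then
\[
|f_j(z)|\le\eps_j^{1/3}\quad\Longrightarrow\quad z\in\CB_{L_j}\quad\Longrightarrow\quad|f_j(z)|\le e^{-\sqrt{L_j}/2}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Pi$ be the indicator of $\{0\}$ and $Q_j$ that of $\{0\}\cup\{|n|>L_j\}$. Put $\psi_0=\delta_0(h(k)-E+i)^{-1}$. For $j\geq1$, let $\psi_j$ be the restriction of $(T+iQ_j)^{-1}\delta_0$ to $|n|\le L_j/2$. By Lemma~\ref{l:absorb}, or by $|\lambda|\le\lambda_0$ if $j=0$, the sequence $\psi_j$ is holomorphic on the complex $2r_j$-neighborhood of $\CG_j$, and
\begin{equation}\label{eq:psi}
(T+i\Pi)\psi_j=\delta_0+O(\eps_j).
\end{equation}
Since $Q_{j+1}\psi_j=\Pi\psi_j$, applying $(T+iQ_{j+1})^{-1}$ gives $\|\psi_{j+1}-\psi_j\|\le\eps_j^{1/2}$. Thus $\psi_j$ stays close to $\psi_0$, and the matrix $G_j=(\psi_j)_0$ has a uniformly bounded inverse. Define
\[
F_j(z)=\tfrac12\big(G_j(z)^{-1}+(G_j(\bar z)^{-1})^*\big),\qquad f_j=\det F_j.
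\]
Then $F_0=h(k)-E$, and (1) follows from Cauchy's estimates.

Let $z$ be real. Pair \eqref{eq:psi} with $\psi_j$, and multiply by $(G_j^*)^{-1}$ on the left and $G_j^{-1}$ on the right. This shows that $G_j^{-1}-i$ is Hermitian up to $O(\eps_j)$. Hence $\Psi=\psi_jG_j^{-1}$ satisfies
\[
\Psi_0=1,\qquad\|\Psi\|\le C,\qquad T\Psi=\delta_0F_j+O(\eps_j).
\]
There is a unit vector $\xi$ with $|F_j\xi|\le|f_j|^{1/\nu}$. The approximate eigenvector $\Psi\xi$ and \eqref{eq:dual} give (2).

Suppose that $|f_j|\le\eps_j^{1/3}$, and let $u$ be the minimizer for $\Phi_{L_j}$. Then
\[
1=\langle u\xi,T\Psi\xi\rangle-\langle(Tu-\delta_0)\xi,\Psi\xi\rangle\le C\Phi_{L_j}\big(e^{\sqrt{L_j}}\eps_j^{1/(3\nu)}+1\big)\le C\Phi_{L_j}.
\]
So $\Phi_M\geq c$ for all $M\le L_j$, and $z\in\CB_{L_j}$. Finally, the test function $\Psi F_j^{-1}$ shows that $|f_j|\Phi_{L_j}\le Ce^{-\sqrt{L_j}}$, which gives the second implication in (3).
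\end{proof}

In particular, the derivatives of $f_j$ up to order $m_0$ are bounded, and they are as close to those of $P$ as we wish, uniformly in $j$. We will often use the following elementary consequence. If $|f_j(z)|\le c|\nabla_kf_j(z)|^2$, then $f_j(\cdot,E)$ has a zero within $2|f_j(z)|/|\nabla_kf_j(z)|$ of $k$, provided the ball of that radius lies in $\CG_j$.

We now fix $E_0$ and choose an open set $U$ of points $z$ in which to work.

\subsection{Regular Energies}
Let $(\kappa,E_0)$ be as in the definition, with $\partial_{k_d}P\neq0$ after permuting coordinates. Write $k=(k',k_d)$. Near $(\kappa,E_0)$ the zero set of $P$ is a graph $k_d=\Gamma(k',E)$. For nonzero multi-indices $\alpha_1,\dots,\alpha_{d-1}$, put
\[
W(k',E)=\det\big(\partial_{k'}^{\alpha_i}\partial_{k_l}\Gamma\big)_{i,l=1}^{d-1}.
\]

\begin{lemma}\label{l:W}
There are $\alpha_1,\dots,\alpha_{d-1}$ and $m\geq0$ such that $\partial_E^mW(\kappa',E_0)\neq0$. If $E_0$ is strongly regular, one can take $m=0$.
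\end{lemma}

\begin{proof}
Fix $E$. If $W(\kappa',E)=0$ for all choices of the $\alpha_i$, then by analyticity some $v'\neq0$ makes $v'\cdot\nabla_{k'}\Gamma(\cdot,E)$ equal to a constant $v_d$. That is, $v=(v',v_d)$ is everywhere tangent to the graph $S_E$ of $\Gamma(\cdot,E)$. This proves the second statement.

If the first statement fails, there is such a $v$ for every $E$ near $E_0$. By analyticity $P(\cdot,E)$ vanishes on $S_E+\R v$, and hence on the sum of $S_E$ and the subtorus $\overline{\R v}\subset\T^d$. It does not vanish on an open set, so every direction of this subtorus is everywhere tangent to $S_E$. We may therefore take $v\in\Z^d\setminus\{0\}$. One such $v$ serves uncountably many $E$, and so $v'\cdot\nabla_{k'}\Gamma\equiv v_d$. This means that $\partial_ve\equiv0$, contrary to regularity.
\end{proof}

Take $m_0>m+\max|\alpha_i|+2$, and let $U$ be a small open ball about $(\kappa,E_0)$. Then $|\partial_{k_d}f_j|\geq c$ on $U\cap\CG_j$, so the zero set of $f_j$ there is locally a graph as well. The derivatives of the graph function are continuous functions of those of $f_j$. Hence its determinant $W$ satisfies
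\begin{equation}\label{eq:W}
|\partial_E^mW|\geq c\qquad\text{at all zeros of $f_j$ in }U\cap\CG_j.
\end{equation}

\subsection{Elliptic Energies}
The zeros of $P(\cdot,E_0)$ are isolated, and hence finite in number. Let $\kappa$ be one of them, and let $\mu$ be the multiplicity of $E_0$ as an eigenvalue of $h(\kappa)$. The leading homogeneous part of $P(\kappa+\xi,E_0+t)$ is a nonzero multiple of $\det(M(\xi)-t)$, where $M(\xi)$ is a Hermitian $\mu\times\mu$ matrix depending linearly on $\xi$. The Hessian in $k$ is nonzero, so $\mu\le2$. If $\mu=1$, then $\partial_EP\ne0$. If $\mu=2$, choose $\xi\neq0$ with $\operatorname{tr}M(\xi)=0$. Then $\det M(\xi)\le0$, so $\partial_E^2P$ and the Hessian in $k$ have opposite signs.

Let $U$ be the union of small open balls $U^i$ with disjoint closures about the points $(\kappa,E_0)$. On each ball we multiply all $f_j$ by a common sign, so that on $U^i\cap\CG_j$,
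\begin{equation}\label{eq:convex}
\operatorname{Hess}_kf_j\geq c,\qquad\text{and}\qquad\partial_Ef_j\geq c\ \text{ or }\ \partial_Ef_j\le-c\ \text{ or }\ \partial_E^2f_j\le-c.
\end{equation}
Which alternative holds depends only on $i$.

\section{Nesting}\label{sec:nest}

We treat both assertions of Theorem~\ref{t:local} at once. In general, $\CL=\{\lambda\}$ is a single coupling and the only free parameter is $E$. If $d\geq3$ and $E_0$ is strongly regular or elliptic, we also allow $\CL=[-\lambda_0,\lambda_0]$, and the free parameters are $(E,\lambda)$. In both cases there are fewer than $d$ parameters, so Lemma~\ref{l:fiber} applies.

Fix $j\geq0$ and abbreviate
\begin{equation}\label{eq:abbr}
j'=\max(j-1,0),\qquad r=r_j,\qquad s=r^5,\qquad N=N_{j+1}.
\end{equation}
Let $X_j(\omega)$ be the set of $x\in\T^d$ for which there are $\lambda\in\CL$ and $z=(k,E)$ such that:
\begin{enumerate}
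\item[(i)] $B(z,r)\subset U\cap\CG_{j'}$;
\item[(ii)] the set $Z=\CB_{L_{j'}}(E)\cap B(k,s)$ contains $k$ and a point at distance $s$ from $k$;
\item[(iii)] every point of $Z+x$ is within $e^{-N}$ of $\CB_N(E)$.
\end{enumerate}
We call $(\lambda,z)$ a \emph{witness} for $x$. Thus $x$ moves a whole piece of the Fermi surface into the resonant set. Using $j'$ in place of $j$ keeps the degree of $X_j$ far below $L_j$.

For Fermi surfaces that have shrunk to points we need a second set. Put $\varrho_j=\exp(-N_j^{1/A^4})$. Call $\CB_{N_j}(E)$ \emph{clustered} if the distance between any two of its points is at most $\varrho_j$ or at least $1/N_j$. Let $Y_j(\omega)$ be the union of the difference sets $\CB_{N_j}(E)-\CB_{N_j}(E)$ over all $E$ and $\lambda\in\CL$ for which $\CB_{N_j}(E)$ is clustered.

\begin{theorem}\label{t:nest}
There is a set $\Omega_1\subset\Omega_0$, depending on $\CL$, with $\mes(\Omega_0\setminus\Omega_1)\le N_4^{-2}$, such that
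\[
\omega n\notin X_j(\omega)\cup Y_j(\omega)\qquad\text{for all }\omega\in\Omega_1,\ j\geq0,\ n\in\CS_{j+1}.
\]
\end{theorem}

Write $f=f_{j'}$ and $\rho=\exp(-N_j^{\sqrt A})$. By Theorem~\ref{t:f}(3), for each witness, $Z$ contains all zeros of $f(\cdot,E)$ in $B(k,s)$, and $|f|\le e^{-4N}$ on $Z$. The next lemma, proved at the end of the section, says that most witnesses see a piece of surface that is not a cylinder.

\begin{lemma}\label{l:trans}
Let $\omega\in\Omega_0$ and suppose that $\mes X_j(\omega)>r$. There are a cube of side $s^2$ in $z$-space and a union of at most $C$ intervals of energies with the following properties. Call a witness \emph{retained} if $z$ is in the cube and $E$ is outside the intervals.
\begin{enumerate}
\item The set of $x$ that have a retained witness has measure at least $r^C$.
\item For every retained witness and every unit vector $v\in\R^d$, there is $k^*\in B(k,s/4)$ with $f(k^*,E)=0$ and $|\partial_vf(k^*,E)|\geq\rho^C$.
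\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{t:nest}}
We first show that
\begin{equation}\label{eq:thin}
\mes X_j(\omega)\le r_j,\qquad\mes Y_j(\omega)\le\varrho_j^{1/2}\qquad\text{for }\omega\in\Omega_0.
\end{equation}
The difference set of a clustered set is covered by $CN_j^{2d}$ balls of radius $2\varrho_j$. Its connected subsets therefore have diameter at most $N_j^C\varrho_j$. By Lemma~\ref{l:fiber}, $\mes Y_j(\omega)\le N_j^C\varrho_j$, which gives the second bound.

Suppose that the first bound fails. Let $\eta=\rho^C\le\rho$ be the lower bound in Lemma~\ref{l:trans}(2). The set of $(x,E,\lambda)$ arising from retained witnesses has degree $L_{j'}^C$, and $\eta^2\le r^CL_{j'}^{-C}$. So Lemma~\ref{l:fiber} gives a connected set $\Upsilon$ in a cube of side $\eta^2$, all of whose points have retained witnesses with \emph{the same} $E$ and $\lambda$. It contains points $y_0,y_1$ with $|y_1-y_0|\geq\eta^2$. Let $k$ belong to the witness of $y_0$, and take $k^*$ from Lemma~\ref{l:trans} for the direction $v$ of $y_1-y_0$.

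Let $\xi$ be any point within $\eta^4$ of $k^*+\frac12(y_0+y_1)$. By Taylor's formula,
\[
f(\xi-y_l,E)=(-1)^l\tfrac12|y_1-y_0|\,\partial_vf(k^*,E)+O(\eta^4),\qquad l=0,1.
\]
The main terms have modulus at least $\eta^3/2$, so the two values have opposite signs. Since $\Upsilon$ is connected, $f(\xi-y,E)=0$ for some $y\in\Upsilon$. The witnesses of $y$ and $y_0$ are within $Cs^2$ of each other, so $\xi-y$ belongs to the set $Z$ of the witness of $y$. By (iii), $\xi$ is within $e^{-N}$ of $\CB_N(E)$. As this holds on a whole ball of radius $\eta^4$, Theorem~\ref{t:ldt} gives
\[
\exp\big(-CN_j^{\sqrt A}\big)\le c\,\eta^{4d}\le\exp\big(-N_j^{A\tau}\big).
\]
This is false, because $A\tau\geq4\sqrt A$. Thus \eqref{eq:thin} holds.

For $j=0,1$ the sets $X_j$ and $Y_j$ do not depend on $\omega$. The map $\omega\mapsto\omega n$ preserves measure for $n\neq0$, so these two stages exclude measure at most $CL_2^b\varrho_0^{1/2}$. For $j\geq2$, the set $X_j\cup Y_j\subset\Omega\times\T^d$ has degree $L_{j-1}^C$, with $C$ independent of $A$. By \eqref{eq:thin} and Lemma~\ref{l:one}, stage $j$ excludes measure at most $L_{j-1}^C/L_j\le L_j^{-1/2}$ from $\Omega_0$. Since $L_2=N_4^A$, the total is less than $N_4^{-2}$. \qed

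\subsection{Proof of Lemma \ref{l:trans}}
Cover $z$-space by $r^{-C}$ cubes of side $s^2$. Choose one whose witnesses account for a set of $x$ of measure at least $r^C$.

\smallskip\noindent\textbf{Case 1: $E_0$ is elliptic.}
We remove no energies. By (ii), $|f(\cdot,E)|\le e^{-4N}$ at $k$ and at a point at distance $s$ from $k$. Strong convexity then gives $|\nabla_kf(z)|\geq cs$. Hence there is a zero $k^0$ within $e^{-3N}$ of $k$. If $|\partial_vf(k^0,E)|\geq s^4$, take $k^*=k^0$. Otherwise $|f(k^0+s^3v,E)|\le Cs^6$, so there is a zero $k^*=k^0+s^3v+O(s^5)$. By \eqref{eq:convex},
\[
\partial_vf(k^*,E)\geq cs^3-s^4-Cs^5\geq s^4\geq\rho.
\]

\smallskip\noindent\textbf{Case 2: $E_0$ is regular.}
Let $\Gamma$ and $W$ now refer to the zero set of $f$. We claim that the intervals can be chosen so that, for each retained witness, $f(\cdot,E)$ has a zero $k^0$ within $Cs^2$ of $k$ at which $|W|\geq\rho$. If $m=0$, this follows from \eqref{eq:W} and we remove no energies.

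If $m\geq1$, then $\lambda$ is fixed, so all witnesses share the same function $f$. Fix one witness $(k_1,E_1)$ in the cube. For $|E-E_1|\le s$, put $k^0(E)=(k_1',\Gamma(k_1',E))$. For every witness $(k,E)$ in the cube, $k^0(E)$ lies within $Cs^2$ of $k$, and hence in $Z$. By \eqref{eq:W} and the usual sublevel estimate for a function whose $m$th derivative is bounded away from zero, the set $\{E:|W(k_1',E)|<\rho\}$ consists of at most $C$ intervals of length at most $C\rho^{1/m}$. These are the intervals we remove.

Fix an energy $E_2$ in one of them. If $x$ has a witness in the cube with energy in that interval, then (iii) puts $(k^0(E_2)+x,E_2)$ within $C\rho^{1/m}$ of $\CB_N$. With $M=N_j^{\sqrt A}$ we have $\CB_N\subset\CB_M$ and $C\rho^{1/m}\le e^{-\sqrt M}$. By Theorem~\ref{t:ldt}, these $x$ have measure at most $e^{-M^\tau}\le\exp(-N_j^4)\ll r^C$. This proves the claim and part (1).

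On the graph, $\partial_vf=g\,\partial_{k_d}f$, where $g=v_d-v'\cdot\nabla_{k'}\Gamma$. If $|v'|$ is below a small constant, then $|g|\geq\frac12$ at $k^0$. Otherwise $|W|\geq\rho$ implies $|\partial^{\alpha_i}g|\geq c\rho$ at $k^0$ for some $i$. Put $\ell=|\alpha_i|$. On the ball of radius $\rho^2$, the Taylor polynomial of $g$ of degree $\ell$ has supremum at least $c\rho^{1+2\ell}$, while the remainder is $O(\rho^{2+2\ell})$. So $|g|\geq\rho^C$ somewhere in this ball, which proves (2). \qed

\section{Absence of Gaps}\label{sec:gaps}

Fix $\omega\in\Omega_1$ and $\lambda\in\CL$. Call $z=(k,E)$ \emph{$j$-admissible} if
\[
B(z,10r_j)\subset U\cap\CG_j,\qquad|f_j(z)|<r_j^{10},\qquad|\nabla_kf_j(z)|>r_j^3.
\]
Both parts of Theorem~\ref{t:local} rest on the next lemma, whose proof closes the section.

\begin{lemma}\label{l:cont}
If $(k,E)$ is $j$-admissible for some $k$ and $j$, then $E$ is an interior point of $\Sigma$.
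\end{lemma}

\subsection{Proof of Theorem \ref{t:local}}
We prove the two conclusions for our fixed $(\omega,\lambda)$, and then count the exceptional parameters. The number $a$ is chosen before $N_0$. We write $\frac12U$ for the union of the concentric balls of half the radius.

\subsubsection{Regular energies}
If $a$ is small, then for every $E\in I$ there is a zero $(k,E)\in\frac12U$ of $P$ with $|\nabla_kP|\geq c$. It is $0$-admissible, so $I\subset\Sigma$.

\subsubsection{Elliptic energies}
Take $a$ so small that all zeros of $P$ with $E\in I$ lie in $\frac12U$. Let $E\in I\cap\partial\Sigma$. By Lemma~\ref{l:cont}, there is no admissible point at energy $E$. We use $U^i$ also for its section at this energy.

On $\CB_{N_0}(E)$ we have $|P|\le e^{-\sqrt{N_0}/2}$ by \eqref{eq:Phi}, so this set lies in $\frac12U$. We also have $|\nabla_kP|\le e^{-\sqrt{N_0}/5}$ there, since otherwise a nearby zero of $P$ would be $0$-admissible. By \eqref{eq:convex}, each $\CB_{N_0}(E)\cap U^i$ has diameter at most $Ce^{-\sqrt{N_0}/5}\le\varrho_3$. Hence $\CB_{N_l}(E)$ is clustered for $l\le3$.

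Put $\CD_j=\CB_{L_j}(E)$. We prove the following by induction on $j\geq0$, for all $z=(k,E)$ with $k\in\CD_j$:
\begin{itemize}
\item[($a_j$)] $B(z,r_j^{1/2})\subset U\cap\CG_{j+1}$;
\item[($b_j$)] $|f_j(z)|<r_j^{10}$, $|\nabla_kf_j(z)|\le r_j^3$, and each $\CD_j\cap U^i$ has diameter at most $r_j^2$.
\end{itemize}

For ($a_j$), let $l\le j$. The set $\CB_{N_l}(E)$ contains $k$ and is clustered; for $l\geq4$ this follows from ($b_{l-3}$), because the set is $\CD_{l-3}$ and $r_{l-3}^2\le\varrho_l$. For $n\in\CS_{l+1}$ we have $\omega n\notin Y_l(\omega)$, so $z+\omega n\notin\CB_{N_l}$. Hence the ball of radius $r_j^{1/2}$ about $z+\omega n$ lies in $\CR_{N_l}\subset\CR_{N_{l+1}}$. This proves ($a_j$).

For ($b_j$), let $z\in U^i$. Put $O_0=U^i$, and $O_j=B(z,r_{j-1}^{1/2})$ for $j\geq1$. By the previous step of the induction, $O_j$ is a convex subset of $U\cap\CG_j$ that contains $B(z,10r_j)$ and $\CD_j\cap U^i$. Theorem~\ref{t:f}(3) gives $|f_j(z)|<r_j^{10}$. Since $z$ is not admissible, $|\nabla_kf_j(z)|\le r_j^3$. This holds at every point of $\CD_j\cap U^i$, so strong convexity on $O_j$ bounds the diameter of that set by $Cr_j^3\le r_j^2$. The induction is complete.

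Each $\CD_j$ is nonempty, for otherwise Lemma~\ref{l:absorb}(1) with $Q=0$ would give $E\notin\Sigma$. By compactness there is $k\in\bigcap_j\CD_j$; put $z=(k,E)$. By Theorem~\ref{t:f}(1), the limit $\beta=\lim_j\partial_Ef_j(z)$ exists, and $|\partial_Ef_j(z)-\beta|\le r_j^{10}$. Choose a sign $\varsigma$ with $\varsigma\beta\le0$. We claim that $E'=E+\varsigma t$ belongs to $\Sigma$ for all $0<t\le3a$.

Let $j\geq0$ be the least index with $t>r_j^2$. From ($b_j$) and \eqref{eq:convex} on $O_j$, we get
\[
-Ct\le f_j(k,E')\le-ct^2,\qquad|\nabla_kf_j(k,E')|\le Ct.
\]
By strong convexity, $f_j(\cdot,E')$ has a zero $\tilde k$ with $|\tilde k-k|\le C\sqrt t$. The point $(\tilde k,E')$ lies well inside $O_j$, because $a$ is small when $j=0$ and $\sqrt t\le r_{j-1}$ when $j\geq1$. Strong convexity also gives
\[
-ct^2\geq f_j(k,E')-f_j(\tilde k,E')\geq-C|\nabla_kf_j(\tilde k,E')|^2.
\]
Thus $|\nabla_kf_j(\tilde k,E')|\geq ct>r_j^3$. So $(\tilde k,E')$ is $j$-admissible, and the claim follows from Lemma~\ref{l:cont}. This is conclusion (2).

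\subsubsection{The exceptional parameters}
If $\CL=[-\lambda_0,\lambda_0]$, the conclusion holds for all $|\lambda|\le\lambda_0$ outside a set of $\omega$ of measure $C/N_0$. Letting $N_0\to\infty$ shows that it holds for all small couplings.

In general, assign to each small $\lambda\neq0$ the largest power of two $N_0$ for which $|\lambda|\le\lambda_0$. The conclusion fails only for $\omega\notin\Omega_1$, and this set has measure at most $C/N_0\to0$. By the Borel--Cantelli lemma, almost every $\omega$ belongs to $\Omega_0$ for all but finitely many of these $N_0$. The couplings assigned to a given $N_0$ have measure $O(N_4)$ with respect to $d\lambda/|\lambda|$, and for each of them $\mes(\Omega_0\setminus\Omega_1)\le N_4^{-2}$. The set of $(\omega,\lambda)$ where the conclusion fails is Borel, and $\sum_{N_0}N_4^{-1}<\infty$. By Fubini's theorem, for almost every $\omega$ the failing couplings near $0$ have finite measure with respect to $d\lambda/|\lambda|$. They therefore have density zero at $0$. \qed

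\subsection{Proof of Lemma \ref{l:cont}}
We show that a $j$-admissible point yields a $(j+1)$-admissible point with the same energy. By induction and Theorem~\ref{t:f}(2), this gives $E\in\Sigma$. Admissibility is an open condition on $z$, so $E$ is then an interior point.

Use the abbreviations \eqref{eq:abbr}. By the implicit function theorem, the zero set of $f_j(\cdot,E)$ near $k$ is a graph $y\mapsto\gamma(y)$ over the hyperplane through $k$ orthogonal to $\nabla_kf_j(z)$. The map $\gamma$ is holomorphic for complex $|y|\le4r^4$, where $|\gamma(y)-k|\le5r^4$. On $B(k,10r^4)$ the derivative of $f_j$ normal to the hyperplane is at least $r^3/2$. We claim that there is a real $y$ with $|y|\le r^4$ such that
\begin{equation}\label{eq:free}
\gamma(y)+\omega n\notin\CB_N(E)\qquad\text{for all }n\in\CS_{j+1}.
\end{equation}

Suppose not. Let $\tilde\gamma$ be a Taylor polynomial of $\gamma$ of degree $CN$, with error at most $e^{-2N}$ for $|y|\le r^4$. The sets
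\[
\{|y|\le r^4:\dist(\tilde\gamma(y)+\omega n,\CB_N(E))\le e^{-2N}\},\qquad n\in\CS_{j+1},
\]
have degree $N^C$ and cover the ball $|y|\le r^4$. One of them has relative measure at least $(3L_{j+1})^{-b}$. By (S2), rescaled, it contains a ball $B(y_0,2s)$.

We check that $(\lambda,(\gamma(y_0),E))$ is a witness for the corresponding vector $\omega n$. Condition (i) holds since $\CG_j\subset\CG_{j'}$. By Theorem~\ref{t:f}(1) and (3), the graph lies in $\CB_{L_{j'}}(E)$, which gives (ii). The same statements give $|f_j|\le e^{-4N}$ on $Z$. So every point of $Z$ is within $e^{-3N}$ of some $\gamma(y)$ with $y\in B(y_0,2s)$, and (iii) follows. Thus $\omega n\in X_j(\omega)$, contrary to Theorem~\ref{t:nest}. This proves the claim.

Take $y$ as in \eqref{eq:free} and put $z'=(\gamma(y),E)$. The ball $B(z',10r_{j+1})$ lies in $B(z,10r_j)$, and by \eqref{eq:free} it lies in $\CG_{j+1}$. Finally, Theorem~\ref{t:f}(1) gives
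\[
|f_{j+1}(z')|\le\eps_j^{1/3}<r_{j+1}^{10},\qquad|\nabla_kf_{j+1}(z')|\geq\tfrac12r_j^3-C\eps_j^{1/3}>r_{j+1}^3.
\]
Hence $z'$ is $(j+1)$-admissible. \qed

\end{document}
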